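\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

\def\bE{\mathbb E}
\def\bP{\mathbb P}
\def\bR{\mathbb R}
\def\bZ{\mathbb Z}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\fg{\mathfrak g}
\def\fn{\mathfrak n}
\def\sB{\mathsf B}
\def\sD{\mathsf D}
\def\eps{\varepsilon}

\begin{document}

\title{Homogenisation on percolation clusters in graphs of polynomial growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this article, we determine the large scale behaviour of the random walk on the infinite cluster of Bernoulli percolation on any transitive graph of superlinear polynomial growth. For every $p>p_c$ and almost every configuration, the rescaled walk converges to a hypoelliptic Brownian motion on a Carnot group, the asymptotic cone of the graph. We also obtain a local limit theorem, the asymptotics of the Green function, and the dimension of the space of harmonic functions with any given non-integer growth exponent. The same results hold for stationary ergodic conductances on nilpotent groups under a moment condition. This solves a problem of Benjamini and Tessera.
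\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Random media and nilpotent geometry}
On $\bZ^d$, the random walk on a supercritical percolation cluster is well understood. Following Barlow's heat kernel bounds \cite{Bar}, the quenched invariance principle was proved by Sidoravicius and Sznitman \cite{SS} for $d\geq4$, and by Berger and Biskup \cite{BB} and Mathieu and Piatnitski \cite{MP} for $d\geq 2$. Barlow and Hambly \cite{BH} obtained the local limit theorem and the asymptotics of the Green function. The harmonic functions of linear growth were classified in \cite{BDKY}, and those of polynomial growth by Armstrong and Dario \cite{AD}. For ergodic environments satisfying moment conditions, see \cite{ADS,DNS}.

The lattices $\bZ^d$ are the simplest transitive graphs of polynomial growth. By the theorems of Gromov, Trofimov \cite{Tro} and Pansu \cite{Pan}, any such graph is quasi-isometric to a nilpotent group and converges after rescaling to a Carnot group. Without disorder, central and local limit theorems are known on nilpotent groups and their periodic graphs \cite{CR,Ale,IKN}, and so are the harmonic functions of polynomial growth \cite{Ale,MPTY}. For periodic homogenisation on the Heisenberg group, see \cite{BMT}. With disorder, the large scale \emph{metric} has been identified by Benjamini and Tessera \cite{BT} and by Cantrell and Furman \cite{CF}.

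In \cite{BT}, Benjamini and Tessera raised the problem of homogenising the random walk, the heat kernel and the Green function in a random environment on a virtually nilpotent Cayley graph. We treat all three here. Our hypotheses allow the conductances to vanish. Thanks to the theorem of Contreras, Martineau and Tassion \cite{CMT}, they cover the whole supercritical phase of percolation.

\subsection{Main result and strategy of the proof}
Let $\cG$ be a connected, locally finite, vertex-transitive graph whose balls of radius $r$ have cardinality comparable to $r^Q$, with $Q\geq2$. Its asymptotic cone is a Carnot group $G$, with Lie algebra $\fg_1\oplus\fg_2\oplus\cdots$ and dilations $\delta_\eps$. The rescaling is realised by maps $\Phi_\eps=\delta_\eps\circ\Phi$, where $\Phi$ is a deterministic map from the vertices to $G$; see Sections \ref{subsec:cone} and \ref{subsec:transitive}.

By a \emph{subLaplacian} we mean an operator $\cL=\sum_jY_j^2$, where the left-invariant vector fields $Y_j$ form a basis of $\fg_1$. It generates a continuous left-invariant diffusion, which we denote by $(\sB_t)$ when it starts at the identity. The law of $\sB_t$ has a smooth density $\mathsf p_t$. For $Q\geq3$, the function $\mathsf g=\int_0^\infty\mathsf p_t\,dt$ is smooth away from the identity and homogeneous of degree $2-Q$; see \cite{Fol}.

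We consider bond percolation on $\cG$ with infinite cluster $\cC$. Let $(\xi_t)$ be the walk on $\cC$ which jumps at rate one along a uniformly chosen open edge. With $\theta(y)$ the open degree of $y$, we set
\begin{equation}\label{eq:kernels}
p_t(x,y)=\frac{P_x(\xi_t=y)}{\theta(y)},\qquad g(x,y)=\int_0^\infty p_t(x,y)\,dt .
\end{equation}
We write $|x|$ for the distance to a base point, and $\cH_\nu(\cC)$ for the space of harmonic functions on $\cC$ which are $O(|x|^\nu)$ at infinity.

\begin{theorem}\label{thm:main}
Let $p_c(\cG)<p\leq1$. There exist a subLaplacian $\cL$ on $G$ and a constant $\bar\theta>0$, both deterministic, such that the following properties hold almost surely.
\begin{enumerate}
\item \emph{Invariance principle.} If $x_\eps\in\cC$ and $\Phi_\eps(x_\eps)\to a$ as $\eps\to0$, then the law of $(\Phi_\eps(\xi_{t/\eps^2}))_{t\geq0}$ under $P_{x_\eps}$ converges in the Skorokhod space to the law of $(a\sB_t)_{t\geq0}$.
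\item \emph{Local limit theorem.} We have
$$
\bar\theta\,\eps^{-Q}p_{t/\eps^2}(x,y)-\mathsf p_t\big(\Phi_\eps(x)^{-1}\Phi_\eps(y)\big)\longrightarrow0,
$$
uniformly for $x,y\in\cC$ and $(t,\Phi_\eps(x),\Phi_\eps(y))$ in a compact subset of $(0,\infty)\times G\times G$.
\item \emph{Green function.} If $Q\geq3$ and $o\in\cC$, then
$$
|y|^{Q-2}\big(\bar\theta\,g(o,y)-\mathsf g(\Phi(y))\big)\longrightarrow0\quad\mbox{as }y\to\infty\mbox{ in }\cC.
$$
\item \emph{Harmonic functions.} If $k\geq0$ is an integer and $k<\nu<k+1$, then $\dim\cH_\nu(\cC)$ is the coefficient of $z^k$ in
$$
(1+z)\prod_{i\geq1}(1-z^i)^{-\dim\fg_i}.
$$
In particular, it is the same for $\cC$ as for $\cG$.
\end{enumerate}
\end{theorem}

Since the jump times form a Poisson process, Part (1) also holds for the simple random walk in discrete time. We do not obtain rates of convergence.

Theorem \ref{thm:main} follows from a statement about stationary networks, Theorem \ref{thm:general}. On $\bZ^d$, the usual approach is to correct the coordinates of the walk into martingales. The additive coordinates of a nilpotent group only describe its abelianisation, so we work with equations instead. We prove that bounded families of rescaled solutions of the heat equation on $\cC$ subconverge, locally uniformly, to solutions of $\partial_tu=\cL u$. All four conclusions are deduced from this compactness property.

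\subsection{Technical ingredients and their origin}
The rescaled group law agrees with the law of $G$ up to terms of higher order. Hence the increments of a test function are described by its horizontal derivatives. We combine this with the classical projection formula for the effective matrix and with Tartar's oscillating test functions; see \cite{JKO} for both. The effective matrix is symmetric, which excludes a drift along $\fg_2$.

We need no isoperimetric inequality on the cluster. We extend functions from $\cC$ to the whole group at the price of a small loss of integrability, as is done on $\bZ^d$ in \cite{AD}. The loss is absorbed by a moment condition, in the spirit of \cite{ADS,DNS}. De Giorgi's iteration then gives a mean value inequality. As the limiting solutions are smooth, this inequality turns convergence in the mean into uniform convergence, and no Harnack inequality is required. Part (4) is proved by comparing three consecutive scales, following the compactness method of \cite{AL,Lin}.

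\subsection{Organisation of the paper}
Section \ref{sec:networks} introduces stationary networks and states the general theorem. The mean value inequality is proved in Section \ref{sec:ineq}, and the compactness property in Section \ref{sec:hom}. We deduce Parts (1)--(3) in Section \ref{sec:limit} and Part (4) in Section \ref{sec:harm}. In Section \ref{sec:perc}, we verify that percolation satisfies our hypotheses.

\section{Stationary networks on nilpotent groups}\label{sec:networks}

In this section, we recall the large scale geometry of nilpotent groups, describe our random environments and prove the ergodic theorem that we need.

\subsection{The graded group at infinity}\label{subsec:cone}
Let $\Gamma$ be a finitely generated torsion-free nilpotent group. We fix a finite symmetric generating set $S$ containing the identity $e$. It defines a word length $|\gamma|$, a distance $d(\gamma,\beta)=|\gamma^{-1}\beta|$ and closed balls $B(\gamma,r)$.

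The group $\Gamma$ is a cocompact lattice in a simply connected nilpotent Lie group $N$, which we identify with its Lie algebra $\fn$ by the exponential map. We denote by $(\fn^i)_{i\geq1}$ the lower central series and choose complements $\fn^i=\fg_i\oplus\fn^{i+1}$. For $a=\sum_i a_i$ with $a_i\in\fg_i$, we set
$$
\delta_\eps a=\sum_i\eps^ia_i,\qquad \|a\|=\max_i|a_i|^{1/i},\qquad \sD_r=\{a:\|a\|<r\},
$$
where $|a_i|$ is a fixed Euclidean norm. By the Baker--Campbell--Hausdorff formula and the inclusion $[\fg_i,\fg_j]\subset\fn^{i+j}$, the group law
$$
a*_\eps b:=\delta_\eps\big(\delta_\eps^{-1}a\cdot\delta_\eps^{-1}b\big)
$$
is polynomial in $(\eps,a,b)$. Its value at $\eps=0$ defines the Carnot group $G=(\fn,*_0)$.

The Lebesgue measure is a Haar measure for all these laws. We fix a bounded Borel set $T$ with $N=\bigsqcup_{\gamma\in\Gamma}\gamma T$, and normalise the measure so that $T$ has measure one. The \emph{cells} $\delta_\eps(\gamma T)=\delta_\eps\gamma*_\eps\delta_\eps T$ then tile $G$. They have measure $\eps^Q$, where $Q=\sum_ii\dim\fg_i$, and their diameters tend to zero locally uniformly.

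We assume $Q\geq2$ and use two classical facts. Firstly, by \cite{Gui} (see also \cite{Bre}),
\begin{equation}\label{eq:growth}
|\gamma|\asymp\|\gamma\|\quad(\gamma\in\Gamma),\qquad \#B(\gamma,r)\asymp r^Q\quad(r\geq1).
\end{equation}
Secondly, for $1\leq q<Q$, finitely supported functions on $\Gamma$ satisfy the Sobolev inequality \cite[Chapter VI]{VSC}
\begin{equation}\label{eq:sobgroup}
\|f\|_{qQ/(Q-q)}\leq C\Big\|\max_{s\in S}|f(\cdot\,s)-f|\Big\|_q .
\end{equation}

\begin{notation}
Let $X_1,\dots,X_m$ be a basis of $\fg_1$, viewed as left-invariant vector fields on $G$. We denote by $\ell_1(a),\dots,\ell_m(a)$ the coordinates of $a_1$ in this basis. The map $\ell:N\to\bR^m$ is a group morphism, and $\ell(S)$ spans $\bR^m$.
\end{notation}

\begin{lemma}\label{lem:geom}
\begin{enumerate}
\item There exists $C_1$ such that, if $\delta_\eps\gamma_\eps\to a$ and $\eta>0$, then $\delta_\eps B(\gamma_\eps,\eta/\eps)\subset a*_0\sD_{C_1\eta}$ for $\eps$ small.
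\item If $K'$ is a neighbourhood of a compact set $K\subset G$, there exists $\eta>0$ such that $\delta_\eps B(\gamma,\eta/\eps)\subset K'$ whenever $\eps\leq1$ and $\delta_\eps\gamma\in K$.
\item If $\phi\in C_c^\infty(G)$, then uniformly in $\gamma\in\Gamma$ and $s\in S$,
$$
\phi(\delta_\eps(\gamma s))-\phi(\delta_\eps\gamma)=\eps\sum_i\ell_i(s)\,X_i\phi(\delta_\eps\gamma)+O(\eps^2).
$$
All the terms vanish when $\delta_\eps\gamma$ lies outside a fixed compact set.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\delta_\eps(\gamma\beta)=\delta_\eps\gamma*_\eps\delta_\eps\beta$ and $\|\delta_\eps\beta\|\leq C\eps|\beta|$. Parts (1) and (2) follow by continuity of $*_\eps$ in all its variables. Part (3) is Taylor's formula for $\eps\mapsto\phi(a*_\eps\delta_\eps s)$ at fixed $a$. The dependence of the law on $\eps$ does not contribute at first order, since $a*_\eps0=a$.
\end{proof}

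\subsection{Admissible networks}
Let $F$ be a finite set and $V=\Gamma\times F$, with $\Gamma$ acting on the left. For $x=(\gamma,i)$, we set $\Phi(x)=\gamma$ and $\Phi_\eps(x)=\delta_\eps\gamma$. Distances, balls and the functions $|\cdot|$, $\|\cdot\|$, $\ell$ are pulled back to $V$ by $\Phi$.

Let $\Gamma$ act ergodically on a probability space $(\Omega,\bP)$, preserving $\bP$. A random function on $V$ is \emph{stationary} when $Z(\gamma\omega,\gamma x)=Z(\omega,x)$, and similarly on $\Gamma$ or $V\times V$. We omit $\omega$ from the notation and write
$$
\langle Z\rangle=\bE\sum_{i\in F}Z(e,i).
$$

A \emph{stationary network} consists of stationary conductances $c(x,y)=c(y,x)\in[0,1]$ which vanish when $d(x,y)>1$, and of a stationary function $\theta$ on $V$ bounded between two positive constants. Its edges are the pairs with $c(x,y)>0$. We assume that, almost surely, there is exactly one infinite connected component $\cC$.

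For $\gamma\in\Gamma$, let $\pi(\gamma)$ be the vertex of $\cC$ closest to $\gamma$. Ties are broken by the $\gamma$-translate of a fixed enumeration of $V$. We set
$$
\mathcal N_\gamma=\{\pi(\gamma s):s\in S\}\cup\big(\cC\cap(\{\gamma\}\times F)\big).
$$

\begin{definition}
Let $R_\gamma$ be the least integer $R\geq1$ such that $\pi(\gamma)$ is joined to each vertex of $\mathcal N_\gamma$ by a path in $B(\gamma,R)$ whose edges have conductance at least $1/R$. The network is \emph{admissible} when
$$
\bE\big[R_e^{2Q(Q+1)}\big]<\infty .
$$
\end{definition}

\begin{ex}
Stationary ergodic conductances in $(0,1]$ on the Cayley graph of $\Gamma$ are admissible when they have a finite negative moment of order $2Q(Q+1)$. Independent, identically distributed conductances in $[c_0,1]$, with $c_0>0$, are admissible on any Cayley graph of a virtually nilpotent group with $Q\geq 2$. In this case, we take for $\Gamma$ a subgroup of finite index and for $F$ a set of coset representatives, and $R_e$ is bounded.
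\end{ex}

For functions on $\cC$, we write $\nabla u(x,y)=u(y)-u(x)$ and
\begin{gather*}
Lu(x)=\frac1{\theta(x)}\sum_yc(x,y)\nabla u(x,y),\qquad |\nabla u|^2(x)=\sum_yc(x,y)\nabla u(x,y)^2,\\
\cE(u,v)=\frac12\sum_{x,y\in\cC}c\,\nabla u\,\nabla v,\qquad \cE(u)=\cE(u,u).
\end{gather*}
The operator $L$ is bounded, self-adjoint and non-positive on $\ell^2(\cC,\theta)$. It generates a walk $(\xi_t)$, whose kernels are defined by \eqref{eq:kernels}. A function is harmonic when $Lu=0$.

\begin{theorem}\label{thm:general}
The conclusions of Theorem \ref{thm:main} hold for every admissible network, with $\bar\theta=\langle\theta1_\cC\rangle$ and with the subLaplacian of Definition \ref{def:L}.
\end{theorem}

\subsection{A localised ergodic theorem}
\begin{notation}
For a function $\phi$ on $G$ and a set $K\subset G$, we write $\phi^\eps=\phi\circ\Phi_\eps$ and $K_\eps=\cC\cap\Phi_\eps^{-1}(K)$. We also set $\mu_\eps=\eps^Q\theta1_\cC/\bar\theta$.
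\end{notation}

\begin{lemma}\label{lem:ergodic}
Let $Z$ be stationary with $\langle|Z|\rangle<\infty$. Almost surely, for all $\phi\in C_c(G)$,
$$
\eps^Q\sum_{x\in V}Z(x)\phi^\eps(x)\longrightarrow\langle Z\rangle\int_G\phi .
$$
\end{lemma}

\begin{proof}
After summing over $F$, we may assume that $Z(\gamma)=z(\gamma^{-1}\omega)$ with $z\in L^1(\Omega)$. Since balls are doubling, the maximal ergodic inequality \cite{Cal} gives
$$
\bP\Big(\sup_{r\geq1}r^{-Q}\sum_{|\gamma|\leq r}|Z(\gamma)|>\lambda\Big)\leq\frac C\lambda\,\bE|z| .
$$
By \eqref{eq:growth}, it therefore suffices to treat a fixed $\phi\in C_c^\infty(G)$ and $z$ in a dense subspace of $L^1(\Omega)$. For $z$ constant, the sum is a Riemann sum over the cells. If $Z(\gamma)=Z'(\gamma s)-Z'(\gamma)$ with $s\in S$ and $Z'$ bounded and stationary, then summation by parts and Lemma \ref{lem:geom} (3) show that the sum is $O(\eps)$. By ergodicity, these two types of functions span a dense subspace.
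\end{proof}

In particular, the image of $\mu_\eps$ under $\Phi_\eps$ converges vaguely to the Haar measure. Every point of $G$ is thus a limit of points $\Phi_\eps(x_\eps)$ with $x_\eps\in\cC$.

\section{Functional inequalities on the infinite cluster}\label{sec:ineq}

From now on and until Section \ref{sec:perc}, we consider an admissible network. Here we transfer \eqref{eq:sobgroup} to macroscopic balls of $\cC$ and deduce a mean value inequality. The constants in these inequalities are deterministic.

\subsection{Extension of functions to the group}
For $u:\cC\to\bR$ and $\gamma\in\Gamma$, we set
$$
\bar u(\gamma)=u(\pi(\gamma)),\qquad Du(\gamma)=\max_{x\in\mathcal N_\gamma}|u(x)-\bar u(\gamma)|,\qquad W_\gamma=R_\gamma^{2Q+2}.
$$
Admissibility means that $\bE[W_e^Q]<\infty$.

\begin{lemma}\label{lem:extension}
We have
$$
W_\gamma^{-1}Du(\gamma)^2\leq C\sum_{x\in\cC\cap B(\gamma,R_\gamma)}\frac{|\nabla u|^2(x)}{(1+d(\gamma,x))^{Q+1}} .
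$$
Consequently, if $U\subset\Gamma$ and $U'$ contains $\cC\cap B(\gamma,R_\gamma)$ for every $\gamma\in U$, then
\begin{equation}\label{eq:extension}
\sum_{\gamma\in U}W_\gamma^{-1}Du(\gamma)^2\leq C\sum_{x\in U'}|\nabla u|^2(x).
\end{equation}
\end{lemma}

\begin{proof}
The paths in the definition of $R_\gamma$ may be chosen self-avoiding, so they have at most $CR_\gamma^Q$ vertices. Along each of their edges, $|\nabla u(x,y)|\leq R_\gamma^{1/2}|\nabla u|(x)$. The Cauchy--Schwarz inequality gives
$$
Du(\gamma)^2\leq CR_\gamma^{Q+1}\sum_{x\in\cC\cap B(\gamma,R_\gamma)}|\nabla u|^2(x).
$$
This implies the first inequality, as $1+d(\gamma,x)\leq2R_\gamma$ in the sum. The second follows because $\sum_\gamma(1+|\gamma|)^{-Q-1}$ is finite.
\end{proof}

\subsection{Good balls and the Sobolev inequality}
\begin{definition}
Given $C_0>0$, a ball $B(\gamma_0,r)$ with $r\geq8$ is \emph{good} when
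\begin{itemize}
\item[(a)] $d(\gamma,\gamma_0)\leq r+R_\gamma$ implies $d(\gamma,\gamma_0)\leq2r$, for every $\gamma\in\Gamma$, and
\item[(b)] $\sum_{\gamma\in B(\gamma_0,2r)}W_\gamma^Q\leq C_0r^Q$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:good}
There is a deterministic choice of $C_0$ such that the following holds almost surely. We have $R_\gamma=o(|\gamma|)$ as $\gamma\to\infty$. Moreover, for any compact set $K\subset G$ and any $\eta>0$, all the balls $B(\gamma_0,\eta/\eps)$ with $\delta_\eps\gamma_0\in K$ are good when $\eps$ is small enough.
\end{lemma}

\begin{proof}
As $\bE[R_e^Q]$ is finite, the series $\sum_\gamma\bP(R_\gamma>\lambda|\gamma|)$ converges for every $\lambda>0$. The Borel--Cantelli lemma gives the first claim, that is, $R_\gamma\leq\lambda|\gamma|+C_\lambda(\omega)$ for every $\lambda>0$.

Let $r=\eta/\eps$. Since $|\gamma_0|\leq C_K/\eps$, the hypothesis in (a) implies
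$$
(1-\lambda)\,d(\gamma,\gamma_0)\leq r+\lambda C_K/\eps+C_\lambda(\omega).
$$
We obtain (a) by choosing $\lambda$, and then $\eps$, small enough. For (b), it suffices by compactness to consider sequences along which $\delta_\eps\gamma_0$ converges. Lemma \ref{lem:geom} (1) and Lemma \ref{lem:ergodic} then bound the upper limit of $\eps^Q\sum_{B(\gamma_0,2r)}W_\gamma^Q$ by $C\eta^Q\bE[W_e^Q]$.
\end{proof}

\begin{lemma}\label{lem:sobolev}
If $B(\gamma_0,r)$ is good and $u$ is supported in $\cC\cap B(\gamma_0,r)$, then
$$
\|u\|_{2Q/(Q-1)}^2\leq Cr\,\cE(u).
$$
\end{lemma}

\begin{proof}
By (a), the functions $\bar u$ and $Du$ are supported in $B(\gamma_0,2r)$. Let $q=2Q/(Q+1)$, so that $qQ/(Q-q)=2Q/(Q-1)$ and $q/(2-q)=Q$. We have $|u(\gamma,i)|\leq|\bar u(\gamma)|+Du(\gamma)$ on $\cC$, and $|\bar u(\gamma s)-\bar u(\gamma)|\leq Du(\gamma)$ for $s\in S$. Hence \eqref{eq:sobgroup} and H\"older's inequality give
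$$
\|u\|_{2Q/(Q-1)}^2\leq C\|Du\|_q^2\leq C\Big(\sum_{\gamma\in B(\gamma_0,2r)}W_\gamma^Q\Big)^{1/Q}\sum_\gamma W_\gamma^{-1}Du(\gamma)^2 .
$$
We conclude with (b) and \eqref{eq:extension}.
\end{proof}

\subsection{The mean value inequality}
We will use the following identity, valid for $\zeta$ finitely supported and checked by expanding the squares:
\begin{equation}\label{eq:cacc}
\cE(\zeta v)=-\sum_x\theta\zeta^2\,v\,Lv+\frac12\sum_{x,y}c(x,y)\,v(x)v(y)\,\nabla\zeta(x,y)^2 .
\end{equation}

\begin{proposition}\label{prop:mean}
Let $B(\gamma_0,r)$ be good. Assume that $\partial_tu=Lu$ on $[t_0-r^2,t_0]\times(\cC\cap B(\gamma_0,r))$. Then, for $x\in\cC\cap B(\gamma_0,r/2)$,
$$
u(t_0,x)^2\leq Cr^{-Q-2}\int_{t_0-r^2}^{t_0}\sum_{y\in\cC\cap B(\gamma_0,r)}u(t,y)^2\,dt .
$$
\end{proposition}

\begin{proof}
For $M>0$ and $\rho_k=(1+2^{-k})/2$, we set
\begin{gather*}
B_k=\cC\cap B(\gamma_0,\rho_kr),\qquad I_k=[t_0-\rho_kr^2,t_0],\\
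v_k=\big(u-M(1-2^{-k})\big)_+,\qquad U_k=r^{-Q-2}\int_{I_k}\sum_{B_k}v_k^2\,dt .
\end{gather*}
It suffices to prove $u(t_0,x)\leq CU_0^{1/2}$, as the argument also applies to $-u$. We may assume $U_0>0$.

Let $n\geq0$ be the largest integer with $2^{-n-2}r\geq2$, and let $k\leq n$. There is a function $\zeta$ with values in $[0,1]$ which equals $1$ on $B_{k+1}$, vanishes where $d(\gamma_0,\cdot)\geq\rho_kr-1$, and satisfies $|\nabla\zeta(x,y)|\leq2^{k+3}/r$ along edges. On $B_k$ we have $\frac12\partial_t(v_k^2)=v_kLu\leq v_kLv_k$. Thus \eqref{eq:cacc} gives
$$
\frac12\frac d{dt}\sum\theta\zeta^2v_k^2+\cE(\zeta v_k)\leq C4^kr^{-2}\sum_{B_k}v_k^2 .
$$
We multiply by a piecewise affine cut-off in time and integrate, which yields
\begin{equation}\label{eq:energy}
\sup_{I_{k+1}}\|\zeta v_k\|_2^2+\int_{I_{k+1}}\cE(\zeta v_k)\,dt\leq C4^kr^QU_k .
\end{equation}
By H\"older's inequality, $\sum|w|^{2+2/Q}\leq\|w\|_{2Q/(Q-1)}^2\|w\|_2^{2/Q}$. Lemma \ref{lem:sobolev} and \eqref{eq:energy} therefore imply
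$$
r^{-Q-2}\int_{I_{k+1}}\sum_{B_{k+1}}v_k^{2+2/Q}\,dt\leq C(4^kU_k)^{1+1/Q}.
$$
Where $v_{k+1}>0$, we have $v_k\geq2^{-k-1}M$. As $Q\geq2$, we obtain
$$
U_{k+1}\leq C_2\,16^kM^{-2/Q}U_k^{1+1/Q},\qquad k\leq n .
$$
We choose $M^2=(16^QC_2)^QU_0$. By induction, $U_k\leq16^{-Qk}U_0$ for $k\leq n$. Since $r<2^{n+4}$, the inequality \eqref{eq:energy} with $k=n$ gives $v_n(t_0,x)^2\leq CU_0$. Hence $u(t_0,x)\leq M+v_n(t_0,x)\leq CU_0^{1/2}$.
\end{proof}

Applying Proposition \ref{prop:mean} to $e^{tL}f$ with $f\in\ell^2$, we obtain by duality, for a good ball,
\begin{equation}\label{eq:diag}
\|p_t(x,\cdot)\|_2\leq Cr^{-Q/2},\qquad x\in\cC\cap B(\gamma_0,r/2),\quad t\geq r^2 .
\end{equation}

\section{The homogenised subLaplacian}\label{sec:hom}

In this section, we construct the operator $\cL$ and prove that it governs the limits of rescaled solutions.

\subsection{Definition and non-degeneracy}
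We consider the Hilbert space of stationary antisymmetric functions $\Psi(x,y)$ on the edges of $\cC$ which have finite norm for the scalar product
$$
(\Psi,\Psi')=\Big\langle\frac12\,1_\cC(x)\sum_yc(x,y)\Psi(x,y)\Psi'(x,y)\Big\rangle .
$$
It contains $\nabla\ell_i$, because $\ell$ is a morphism. Let $\Psi_i$ be the orthogonal projection of $\nabla\ell_i$ onto the orthogonal complement of $\{\nabla\chi:\chi\mbox{ bounded and stationary}\}$.

By stationarity, $x$ and $y$ may be exchanged in the expectation above. This gives $(\Psi_i,\nabla\chi)=-\langle\chi1_\cC\sum_yc\,\Psi_i\rangle$. Taking for $\chi$ the sign of the inner sum, we find that almost surely
\begin{equation}\label{eq:divfree}
\sum_yc(x,y)\Psi_i(x,y)=0,\qquad x\in\cC .
\end{equation}

\begin{definition}\label{def:L}
We set
$$
Z_{ij}(x)=\frac12\,1_\cC(x)\sum_yc(x,y)\Psi_i(x,y)\nabla\ell_j(x,y),\qquad A_{ij}=\langle Z_{ij}\rangle,\qquad \cL=\frac1{\bar\theta}\sum_{i,j=1}^mA_{ij}X_jX_i .
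$$
\end{definition}

\begin{lemma}
The matrix $A$ is symmetric and positive definite, so $\cL$ is a subLaplacian.
\end{lemma}

\begin{proof}
We have $A_{ij}=(\Psi_i,\nabla\ell_j)=(\Psi_i,\Psi_j)$. Thus $A$ is symmetric, and for $\alpha\in\bR^m$ the number $\alpha\cdot A\alpha$ is the infimum of $(\nabla v,\nabla v)$ over the functions $v=\alpha\cdot\ell+\chi$ with $\chi$ bounded and stationary. For such a function, $\bar v(\gamma)-\alpha\cdot\ell(\gamma)$ is stationary. It is integrable, being $O(R_\gamma)$. Hence, for $s\in S$,
$$
|\alpha\cdot\ell(s)|^2=\big|\bE[\bar v(s)-\bar v(e)]\big|^2\leq\bE[W_e]\;\bE\big[W_e^{-1}Dv(e)^2\big]\leq C(\nabla v,\nabla v).
$$
The last step uses Lemma \ref{lem:extension} and the stationarity of $1_\cC|\nabla v|^2$. As $\ell(S)$ spans $\bR^m$, the statement follows.
\end{proof}

For each integer $n\geq1$, we choose bounded stationary functions $\chi_i^n$ such that
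$$
\Theta_i^n:=\nabla\ell_i+\nabla\chi_i^n-\Psi_i
$$
has norm at most $1/n$. Below, Lemma \ref{lem:ergodic} is applied only to $\theta1_\cC$, $W$, $W^Q$, $Z_{ij}$, $1_\cC\sum_yc|\Psi_i|$ and $1_\cC\sum_yc(\Theta_i^n)^2$, to their absolute values, and to the truncations of all these at integer levels. This family is countable. We now fix an environment for which these limits, Lemma \ref{lem:good} and \eqref{eq:divfree} hold. Constants may depend on it, but never on $\eps$.

\subsection{Convergence of solutions}
We say that $u_\eps(t,x)$ converges \emph{locally uniformly} to $u$ on $I\times O$ when $u_\eps(t,x)-u(t,\Phi_\eps(x))\to0$ uniformly on $J\times K_\eps$, for every compact set $J\times K\subset I\times O$. Local boundedness is understood in the same way.

\begin{theorem}\label{thm:compact}
Let $I$ be an open interval and $O\subset G$ an open set. Let $u_\eps:I\times\cC\to\bR$ be smooth in $t$ and indexed by a sequence $\eps\to0$. Assume that, for every compact set $J\times K\subset I\times O$ and for $\eps$ small,
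$$
\partial_tu_\eps=\eps^{-2}Lu_\eps\ \mbox{ on }J\times K_\eps,\qquad \sup_{t\in J}\ \eps^Q\sum_{K_\eps}\big(u_\eps^2+(\partial_tu_\eps)^2\big)\leq C_{J,K}.
$$
Then a subsequence converges locally uniformly to a smooth solution of $\partial_tu=\cL u$ on $I\times O$.
\end{theorem}

In particular, locally bounded sequences of harmonic functions subconverge to solutions of $\cL u=0$. The proof relies on two lemmata concerning a fixed time. For $u_\eps:\cC\to\bR$, we denote by $\tilde u_\eps$ the function on $G$ equal to $\bar u_\eps(\gamma)$ on the cell $\delta_\eps(\gamma T)$.

\begin{lemma}\label{lem:strong}
Assume that $u_\eps$ and $f_\eps:=\eps^{-2}Lu_\eps$ are locally bounded on $O$. Then, for $K\subset O$ compact and $\eps$ small,
\begin{equation}\label{eq:grad}
\eps^{Q-2}\sum_{K_\eps}|\nabla u_\eps|^2\leq C_K,
\end{equation}
and a subsequence of $\tilde u_\eps$ converges in $L^1_{loc}(O)$ to some $u\in L^\infty_{loc}(O)$. Along any such subsequence, we have
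\begin{equation}\label{eq:L1}
\limsup_{\eps\to0}\ \eps^Q\sum_{K_\eps}|u_\eps-v^\eps|\leq\#F\int_{K'}|u-v|
\end{equation}
for every continuous $v$ and every compact neighbourhood $K'\subset O$ of $K$. Moreover, for $Z=\theta1_\cC$ or $Z=Z_{ij}$, and for $\phi\in C_c(O)$,
\begin{equation}\label{eq:product}
\eps^Q\sum_{\cC}Z\,u_\eps\,\phi^\eps\longrightarrow\langle Z\rangle\int u\,\phi .
\end{equation}
\end{lemma}

\begin{proof}
We obtain \eqref{eq:grad} from \eqref{eq:cacc} with $\zeta=\psi^\eps$, where $\psi\in C_c^\infty(O)$ equals $1$ near $K$.

By Lemma \ref{lem:good}, $R_\gamma=o(1/\eps)$ uniformly for $\delta_\eps\gamma\in K$. For $\eps$ small, Lemma \ref{lem:geom} (2) then shows that $\cC\cap B(\gamma,R_\gamma)\subset K'_\eps$. In particular, $\tilde u_\eps$ is locally bounded. By the Cauchy--Schwarz inequality, \eqref{eq:extension}, \eqref{eq:grad} and Lemma \ref{lem:ergodic},
\begin{equation}\label{eq:DL1}
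\eps^Q\sum_{\delta_\eps\gamma\in K}Du_\eps(\gamma)\leq C\Big(\eps^Q\sum_{\delta_\eps\gamma\in K}W_\gamma\Big)^{1/2}\Big(\eps^Q\sum_{K'_\eps}|\nabla u_\eps|^2\Big)^{1/2}\leq C\eps .
\end{equation}

Let $\|z\|\leq\eta$ with $\eta$ small. For $w\in T$, we write $w\cdot\delta_\eps^{-1}z=\beta w'$ with $\beta\in\Gamma$ and $w'\in T$. Set $\lambda=1+\eta/\eps$. Then $\delta_{1/\lambda}\beta$ is a $*_{1/\lambda}$-product of three bounded elements, so $|\beta|\leq C\lambda$ by \eqref{eq:growth}. At the point $b=\delta_\eps(\gamma w)$, we have
$$
\tilde u_\eps(b*_\eps z)-\tilde u_\eps(b)=\bar u_\eps(\gamma\beta)-\bar u_\eps(\gamma),
$$
and $\beta$ does not depend on $\gamma$. We write $\beta$ as a word in $S$, sum over $\gamma$ and integrate over $w$. Lemma \ref{lem:geom} (2) and \eqref{eq:DL1} on a larger compact set give
$$
\int_K|\tilde u_\eps(b*_\eps z)-\tilde u_\eps(b)|\,db\leq C(\eta+\eps).
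$$
Let $\varrho$ be a smooth probability density supported in $\sD_\eta$. The functions
$$
b\longmapsto\int\tilde u_\eps(b*_\eps z)\varrho(z)\,dz=\int\tilde u_\eps(z)\varrho((-b)*_\eps z)\,dz
$$
are bounded and equicontinuous on $K$, and lie within $C(\eta+\eps)$ of $\tilde u_\eps$ in $L^1(K)$. Ascoli's theorem and a diagonal argument give the convergent subsequence.

The inequality \eqref{eq:L1} follows from $|u_\eps(\gamma,i)-\bar u_\eps(\gamma)|\leq Du_\eps(\gamma)$ and \eqref{eq:DL1}. When $Z$ is bounded, \eqref{eq:product} follows from \eqref{eq:L1} and Lemma \ref{lem:ergodic}, by approximating $u$ in $L^1(K')$ with continuous functions. In general we truncate $Z$. Since $u_\eps$ is locally bounded, the part $Z1_{|Z|>n}$ contributes at most $C\langle|Z|1_{|Z|>n}\rangle$ in the limit, and this tends to zero as $n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:equation}
In the setting of Lemma \ref{lem:strong}, assume that $\tilde u_\eps\to u$ in $L^1_{loc}(O)$. Then
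$$
\sum_\cC\mu_\eps\,f_\eps\,\phi^\eps\longrightarrow\int u\,\cL\phi,\qquad\phi\in C_c^\infty(O).
$$
\end{lemma}

\begin{proof}
We fix $n$ and set $\psi_i=(X_i\phi)^\eps$ and $\varphi=\phi^\eps+\eps\sum_i\chi_i^n\psi_i$. For a function $v$, we write $\hat v(x,y)=(v(x)+v(y))/2$. By Lemma \ref{lem:geom} (3), we have along edges
$$
\nabla\varphi=\eps\sum_i\hat\psi_i\,(\Psi_i+\Theta_i^n)+O_n(\eps^2).
$$
We insert this in the identity
$$
\eps^Q\sum\theta f_\eps\varphi=-\eps^{Q-2}\cE(u_\eps,\varphi),
$$
whose left-hand side is $\bar\theta\sum\mu_\eps f_\eps\phi^\eps+O_n(\eps)$. By \eqref{eq:grad} and the Cauchy--Schwarz inequality, the remainder $O_n(\eps^2)$ contributes $O_n(\eps)$. With Lemma \ref{lem:ergodic}, the same argument shows that the terms $\Theta_i^n$ contribute at most $C/n$ in the limit, where $C$ is independent of $n$.

It remains to compute the contribution of the $\Psi_i$. We have $\nabla(\psi_iu_\eps)=\hat\psi_i\nabla u_\eps+\hat u_\eps\nabla\psi_i$, and $\sum_{x,y}c\,\Psi_i\nabla(\psi_iu_\eps)=0$ by \eqref{eq:divfree}. Since $\Psi_i\nabla\psi_i$ is symmetric in $(x,y)$, we obtain
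\begin{align*}
-\frac{\eps^{Q-1}}2\sum_i\sum_{x,y}c\,\Psi_i\,\hat\psi_i\,\nabla u_\eps
&=\frac{\eps^{Q-1}}2\sum_i\sum_xu_\eps(x)\sum_yc\,\Psi_i\,\nabla\psi_i\\
&=\eps^Q\sum_{i,j}\sum_xZ_{ij}\,u_\eps\,(X_jX_i\phi)^\eps+O(\eps).
\end{align*}
The last line uses Lemma \ref{lem:geom} (3), and Lemma \ref{lem:ergodic} for the remainder. By \eqref{eq:product}, it converges to $\bar\theta\int u\,\cL\phi$. We conclude by letting $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
Both $u_\eps$ and $\partial_tu_\eps$ solve the equation. They are therefore locally bounded, by Lemma \ref{lem:good} and Proposition \ref{prop:mean}. We apply Lemma \ref{lem:strong} at rational times and use the Lipschitz bound in time. This gives a subsequence along which $\tilde u_\eps(t)\to u(t)$ in $L^1_{loc}(O)$ for every $t\in I$, and $t\mapsto u(t)$ is continuous in $L^1_{loc}(O)$. By \eqref{eq:product}, Lemma \ref{lem:equation} and dominated convergence,
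$$
\int(u(t_2)-u(t_1))\,\phi=\int_{t_1}^{t_2}\!\!\int u(t)\,\cL\phi\;dt,\qquad\phi\in C_c^\infty(O).
$$
Thus $\partial_tu=\cL u$ in the sense of distributions, and $u$ is smooth by H\"ormander's theorem \cite{Hor}.

To prove the locally uniform convergence, let $(t_\eps,\Phi_\eps(x_\eps))\to(t,a)\in I\times O$ along any further subsequence. We apply Proposition \ref{prop:mean} to $u_\eps-u(t,a)$ on the ball of radius $\eta/\eps$ centred at $x_\eps$. The local bound on $u_\eps$, Lemma \ref{lem:geom} (1) and \eqref{eq:L1} with $v$ constant give
$$
\limsup_{\eps\to0}|u_\eps(t_\eps,x_\eps)-u(t,a)|^2\leq C\eta^{-Q-2}\int_{t-\eta^2}^{t}\int_{a*_0\sD_{2C_1\eta}}|u(t',b)-u(t,a)|\,db\,dt',
$$
with $C$ independent of the small parameter $\eta$. As $u$ is continuous, the right-hand side tends to zero with $\eta$.
\end{proof}

\section{Limit theorems for the random walk}\label{sec:limit}

We now prove Parts (1)--(3) of Theorem \ref{thm:general}, starting with the convergence of the semigroup. Products of points of $G$ are taken for the law $*_0$.

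\subsection{The semigroup and the heat kernel}
\begin{lemma}\label{lem:semigroup}
For $\phi\in C_c^\infty(G)$, the functions $u_\eps(t)=e^{tL/\eps^2}\phi^\eps$ converge to $e^{t\cL}\phi$ locally uniformly on $(0,\infty)\times G$.
\end{lemma}

\begin{proof}
By the spectral theorem, we have in $\ell^2(\mu_\eps)$
$$
\|u_\eps(t)\|+t\|\partial_tu_\eps(t)\|\leq C,\qquad\|u_\eps(t)-\phi^\eps\|^2\leq Ct\,\eps^{Q-2}\cE(\phi^\eps)\leq C't .
$$
Theorem \ref{thm:compact} applies to any sequence $\eps\to0$, and each limit $u$ satisfies $\|u(t)-\phi\|_{L^2(G)}^2\leq C't$. Hence $w=u-e^{t\cL}\phi$ is a smooth solution which is bounded in $L^2(G)$ on bounded time intervals and tends to zero in $L^2(G)$ as $t\to0$. Let $\zeta\in C_c^\infty(G)$ equal $1$ near the identity, and set $\zeta_r=\zeta\circ\delta_{1/r}$. Integration by parts gives $\frac d{dt}\int\zeta_r^2w^2\leq Cr^{-2}\int w^2$. Integrating in time and letting $r\to\infty$, we find $w=0$.
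\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general} (2)]
By compactness, it suffices to consider a sequence with $\Phi_\eps(x_\eps)\to a$. We set $w_\eps(t,y)=\bar\theta\eps^{-Q}p_{t/\eps^2}(x_\eps,y)$. By \eqref{eq:diag}, Lemma \ref{lem:good} and the spectral theorem, $w_\eps$ satisfies the hypotheses of Theorem \ref{thm:compact} on $(0,\infty)\times G$. If $w$ is the limit of a subsequence and $\phi\in C_c^\infty(G)$, then Lemma \ref{lem:semigroup} gives
$$
\int w(t)\,\phi=\lim\sum\mu_\eps w_\eps(t)\phi^\eps=\lim e^{tL/\eps^2}\phi^\eps(x_\eps)=e^{t\cL}\phi(a).
$$
Therefore $w(t,b)=\mathsf p_t(a^{-1}b)$, and the whole sequence converges.
\end{proof}

\subsection{The invariance principle}
\begin{proof}[Proof of Theorem \ref{thm:general} (1)]
We write $\xi^\eps_t=\Phi_\eps(\xi_{t/\eps^2})$. By Lemma \ref{lem:semigroup}, if $\Phi_\eps(y_\eps)\to b$ and $t_\eps\to t>0$, then the law of $\xi^\eps_{t_\eps}$ under $P_{y_\eps}$ converges to that of $b\sB_t$. The convergence is vague, hence weak since the limit is a probability measure. The Markov property then gives the convergence of the finite-dimensional distributions.

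For tightness, let $d_G$ be a left-invariant Carnot--Carath\'eodory distance on $G$. Given $\eta,h>0$, let $\tau$ be the first time at which $d_G(\xi^\eps_0,\xi^\eps_t)>\eta$. On the event $\{\tau\leq h\}$, the point $\xi^\eps_{2h}$ is at distance at least $\eta/2$ from $\xi^\eps_0$ or from $\xi^\eps_\tau$, and $2h-\tau\in[h,2h]$. If $\xi_0^\eps$ lies in a compact set $K$, then $\xi^\eps_\tau$ lies in a compact set independent of $\eps\leq1$. The strong Markov property and the convergence above thus yield
$$
\limsup_{\eps\to0}\sup_{x\in K_\eps}P_x(\tau\leq h)\leq2\sup_{h\leq t\leq2h}P\big(d_G(0,\sB_t)\geq\eta/2\big).
$$
By scaling, the right-hand side tends to zero with $h/\eta^2$. Taking $\eta$ large shows that, with high probability, the process stays in a compact set up to any fixed time. Taking $h$ small and using the strong Markov property verifies Aldous's tightness criterion \cite{Ald}.
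\end{proof}

\subsection{The Green function}
\begin{proof}[Proof of Theorem \ref{thm:general} (3)]
All large balls centred at $e$ are good. By \eqref{eq:diag} with radius $\sqrt{t/2}$ and the semigroup property, we have for $r$ large
\begin{equation}\label{eq:largetime}
p_t(o,y)\leq Ct^{-Q/2},\qquad|y|\leq r,\quad t\geq8r^2 .
\end{equation}
As $Q\geq3$, it follows that $g(o,y)\leq g(o,o)<\infty$. Splitting the time integral at $8r^2$ gives $\sum_{|y|\leq r}g(o,y)\leq Cr^2$.

We set $M(r)=\sup_{|y|\geq r}g(o,y)$. For $|y|$ large, the ball of radius $|y|/2$ centred at $y$ is good, by Lemma \ref{lem:good} with $\eps=1/|y|$. The function $g(o,\cdot)$ is harmonic on this ball, so Proposition \ref{prop:mean} gives
$$
g(o,y)^2\leq C|y|^{-Q}M(|y|/2)\sum_{|x|\leq2|y|}g(o,x)\leq C|y|^{2-Q}M(|y|/2).
$$
Thus $M'(r)=r^{Q-2}M(r)$ satisfies $M'(r)^2\leq CM'(r/2)$ for $r$ large, and is therefore bounded.

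The functions $g_\eps=\bar\theta\eps^{2-Q}g(o,\cdot)$ are consequently locally bounded on $G\setminus\{0\}$, and Theorem \ref{thm:compact} applies to them. For $\phi\in C_c^\infty(G)$, we have
$$
\sum\mu_\eps g_\eps\phi^\eps=\int_0^\infty e^{tL/\eps^2}\phi^\eps(o)\,dt\longrightarrow\int_0^\infty e^{t\cL}\phi(0)\,dt=\int\mathsf g\,\phi .
$$
Here we have used Lemma \ref{lem:semigroup}, and the bound $C\min(1,t^{-Q/2})$ on the integrand given by \eqref{eq:largetime}. Hence $g_\eps\to\mathsf g$ locally uniformly on $G\setminus\{0\}$. We conclude by taking $\eps=1/|y|$ and using the homogeneity of $\mathsf g$.
\end{proof}

\section{Harmonic functions of polynomial growth}\label{sec:harm}

This section contains the proof of Theorem \ref{thm:general} (4). We first study solutions on $G$, and then show that slow growth on the cluster passes from each large scale to the preceding one.

\subsection{Harmonic polynomials}
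Let $\cP_k$ be the space of polynomials on $G$ of degree at most $k$ for the dilations, and let $\cP_k^0$ be the kernel of $\cL$ in $\cP_k$.

\begin{lemma}\label{lem:poly}
We have $\sum_k\dim\cP_k^0\,z^k=(1+z)\prod_i(1-z^i)^{-\dim\fg_i}$.
\end{lemma}

\begin{proof}
Since $\sum_k\dim\cP_k\,z^k=(1-z)^{-1}\prod_i(1-z^i)^{-\dim\fg_i}$, it suffices to check the known fact that $\cL:\cP_k\to\cP_{k-2}$ is onto. Write $\cL=\sum_jY_j^2$. Let $H$ be the normal subgroup whose Lie algebra is spanned by $Y_2,\dots,Y_m$ and the $\fg_i$ with $i\geq2$. In the coordinates $\exp(sY_1)h$, with $h\in H$, the fields $Y_1-\partial_s,Y_2,\dots,Y_m$ act on $h$ only and lower the degree in $h$ by one. For $P$ homogeneous, $\cL(s^{j+2}P(h))$ is therefore equal to $(j+2)(j+1)s^jP(h)$ plus terms of the same total degree and of lower degree in $h$. We conclude by induction on the degree in $h$.
\end{proof}

We write $M_r(w)=\sup_{\sD_r}|w|$ for a function on $G$, and $M_r(u)=\max\{|u(x)|:x\in\cC,\ \|x\|<r\}$ for a function on $\cC$. Let $\Pi w\in\cP_k$ be the part of degree at most $k$ of the Taylor series of $w$ at $0$. If $\cL w=0$, then $\Pi w\in\cP_k^0$ because $\cL$ is homogeneous.

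\begin{lemma}\label{lem:three}
Let $k<\sigma<k+1$. There exists $\rho\in(0,1/2)$ with the following properties.
\begin{enumerate}
\item Every $P\in\cP_k$ satisfies $M_{1/\rho}(P)\leq\frac12\rho^{-\sigma}M_1(P)$.
\item If $\cL w=0$ on $\sD_{1/\rho}$, $M_1(w)=1$ and $M_{1/\rho}(w)\leq\rho^{-\sigma}$, then $\Pi w\neq0$ and $M_\rho(w)>\rho^\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
The equivalence of norms on $\cP_k$ and scaling give $M_{r/\rho}(P)\leq C\rho^{-k}M_r(P)$. This proves (1) for $\rho$ small. Interior hypoelliptic estimates, Taylor's formula and scaling give
$$
M_r(w-\Pi w)\leq C(\rho r)^{k+1}M_{1/\rho}(w),\qquad r\leq1.
$$
For $\rho$ small, we obtain $M_1(\Pi w)\geq1/2$, and then $M_\rho(w)\geq\rho^k/(2C)-C\rho^{2k+2-\sigma}>\rho^\sigma$.
\end{proof}

\subsection{Propagation of slow growth}
We fix $\sigma$ and $\rho$ as in Lemma \ref{lem:three}, and set $r_j=\rho^{-j}$.

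\begin{definition}
A function $u$ on $\cC$ is \emph{slow at} $j$ when it is harmonic on $\{\|x\|<r_{j+1}\}$ and satisfies $M_{r_{j+1}}(u)\leq\rho^{-\sigma}M_{r_j}(u)$.
\end{definition}

\begin{lemma}\label{lem:slow}
There exists $j_0$ such that any function which is slow at some $j>j_0$ is slow at $j-1$.
\end{lemma}

\begin{proof}
Otherwise, for infinitely many $j$ there is a function $u_j$, slow at $j$, with $M_{r_j}(u_j)=1$ and $M_{r_{j-1}}(u_j)<\rho^\sigma$. By Theorem \ref{thm:compact} with $\eps=1/r_j$, a subsequence converges locally uniformly on $\sD_{1/\rho}$ to a solution $w$. Since $\Phi_\eps(\cC)$ becomes dense, we have $M_1(w)=1$, $M_{1/\rho}(w)\leq\rho^{-\sigma}$ and $M_\rho(w)\leq\rho^\sigma$. This contradicts Lemma \ref{lem:three} (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general} (4)]
By Lemma \ref{lem:poly}, we have to show that $\dim\cH_\nu(\cC)=\dim\cP_k^0$.

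\emph{Upper bound.} We take $\sigma\in(\nu,k+1)$. Any element of $\cH_\nu(\cC)$ is slow at infinitely many $j$, hence at all $j\geq j_0$. Let $E\subset\cH_\nu(\cC)$ have finite dimension $n$. For $j$ large, $M_{r_j}$ is a norm on $E$. By Auerbach's lemma, $E$ has a basis of unit vectors $u_1^j,\dots,u_n^j$ with
$$
M_{r_j}\Big(\sum_i\alpha_iu_i^j\Big)\geq\max_i|\alpha_i|,\qquad\alpha\in\bR^n .
$$
We apply Theorem \ref{thm:compact} with $\eps=1/r_j$ to these bases. The limits span an $n$-dimensional space of solutions on $\sD_{1/\rho}$, on which $M_{1/\rho}\leq\rho^{-\sigma}M_1$. By Lemma \ref{lem:three} (2), $\Pi$ maps this space injectively into $\cP_k^0$.

\emph{Lower bound.} We now take $\sigma=\nu$. For $\lambda>1/\rho$, let $\tau_\lambda$ denote the exit time from $\sD_\lambda$. For $P\in\cP_k^0$, the function
$$
u_\eps^P(x)=E_x\big[P(\xi^\eps_{\tau_\lambda})\big]
$$
is harmonic and uniformly bounded on $(\sD_\lambda)_\eps$, and depends linearly on $P$.

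The exit times of $a\sB$ are finite, since $\ell(\sB_t)$ is a non-degenerate Brownian motion. They are monotone in $\lambda$, so for each $a$ only countably many values of $\lambda$ are discontinuities with positive probability. We choose $\lambda$ outside these values for all $a$ in a countable dense subset of $G$. For such a point $a\in\sD_\lambda$, the exit position is almost surely a continuous function of the path. Part (1) and optional stopping then give
$$
u_\eps^P(x_\eps)\longrightarrow E\big[P(a\sB_{\tau_\lambda})\big]=P(a)\qquad\mbox{when }\Phi_\eps(x_\eps)\to a .
$$
By Theorem \ref{thm:compact}, $u_\eps^P\to P$ locally uniformly on $\sD_\lambda$.

Let $E_j=\{u^P_{1/r_j}:P\in\cP_k^0\}$. For $j$ large, this space has dimension $\dim\cP_k^0$ and $M_{r_j}$ is a norm on it. All its elements are slow at $j$, by Lemma \ref{lem:three} (1). Lemma \ref{lem:slow} gives
$$
M_{r_i}(u)\leq(r_i/r_{j_0})^\nu M_{r_{j_0}}(u),\qquad u\in E_j,\quad j_0\leq i\leq j .
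$$
In particular, restriction to the finite set $\cC\cap\{\|x\|<r_{j_0}\}$ is injective on $E_j$. We choose a basis of $E_j$ whose restriction to this set is orthonormal. Along a subsequence, these bases converge pointwise on $\cC$. The limits are linearly independent elements of $\cH_\nu(\cC)$.
\end{proof}

\section{Supercritical percolation}\label{sec:perc}

It remains to deduce Theorem \ref{thm:main} from Theorem \ref{thm:general}. We first encode percolation on $\cG$ as a stationary network, and then check the moment condition.

\subsection{From transitive graphs to stationary networks}\label{subsec:transitive}
By Trofimov's theorem \cite{Tro}, the vertices of $\cG$ admit an $\mathrm{Aut}(\cG)$-invariant partition into finite blocks such that the group induced on the set of blocks is finitely generated, virtually nilpotent and has finite stabilisers. Let $\Gamma$ be a torsion-free nilpotent subgroup of finite index in this group. It acts freely on the blocks with finitely many orbits, so the set of blocks can be identified with $\Gamma\times F_0$, where $F_0$ is finite.

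For a vertex $x$, let $\Phi(x)\in\Gamma$ be the first coordinate of its block. The map $\Phi$ is a quasi-isometry. Hence $\Gamma$ has growth exponent $Q$, and the group $G$ of Section \ref{subsec:cone} is the asymptotic cone of $\cG$, up to bi-Lipschitz equivalence \cite{Pan}. We choose $S$ so large that $d(\Phi(x),\Phi(y))\leq1$ for adjacent vertices.

All the blocks have the same cardinality $n_0$. We enumerate each of them uniformly at random, independently of each other and of the percolation. This identifies the vertex set with $V=\Gamma\times F$, where $F=F_0\times\{1,\dots,n_0\}$. We let $c$ be the indicator function of the open edges, and $\theta$ the maximum of $1$ and the open degree.

Each $\gamma\in\Gamma$ lifts to an automorphism of $\cG$, which preserves the joint law of the percolation and of the enumerations. Therefore the law of $(c,\theta)$ is $\Gamma$-invariant. It has a finite range of dependence, so it is ergodic. The conclusions of Theorem \ref{thm:main} do not involve the enumerations.

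\subsection{The moment condition}
We fix a vertex of $\cG$ and denote by $\Lambda_n$ the ball of radius $n$ around it. Let $\mathcal A_n$ be the event that the following two properties hold:
\begin{itemize}
\item an open path joins $\Lambda_n$ to the boundary of $\Lambda_{10n}$;
\item at most one cluster of the configuration restricted to $\Lambda_{5n}$ meets both $\Lambda_{2n}$ and the boundary of $\Lambda_{5n}$.
\end{itemize}

\begin{theorem}[{Contreras--Martineau--Tassion \cite[Proposition 1.3]{CMT}}]\label{thm:CMT}
If $\cG$ is a transitive graph of polynomial growth with $Q\geq2$ and if $p>p_c(\cG)$, then $\bP(\mathcal A_n)\geq1-e^{-\sqrt n}$ for all $n$ large enough.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $p=1$, the variable $R_e$ is bounded. Assume $p_c<p<1$, and let $J\geq0$ be the least integer such that $\mathcal A_{2^j}$ holds for all $j\geq J$. By Theorem \ref{thm:CMT}, the variable $2^J$ has finite moments of all orders.

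Let $n=2^j$ with $j\geq J$. The open paths provided by $\mathcal A_n$ and $\mathcal A_{2n}$ both join $\Lambda_{2n}$ to the boundary of $\Lambda_{5n}$, so they belong to the same cluster. It follows that an infinite cluster meets $\Lambda_{2^J}$. Moreover, any two vertices of $\Lambda_{2n}$ which lie in infinite clusters are joined by an open path inside $\Lambda_{5n}$. In particular, the infinite cluster $\cC$ is unique.

As $\Phi$ is a quasi-isometry, the set $\mathcal N_e$ is contained in $\cC\cap\Lambda_{C2^J}$. Its vertices are therefore joined by open paths inside $\Lambda_{C'2^J}$, and $R_e\leq C''2^J$ with deterministic constants. The network is admissible, and Theorem \ref{thm:general} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ald} D. Aldous, \emph{Stopping times and tightness}, Ann. Probab. 6 (1978).
\bibitem{Ale} G. Alexopoulos, \emph{Random walks on discrete groups of polynomial volume growth}, Ann. Probab. 30 (2002).
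\bibitem{ADS} S. Andres, J.-D. Deuschel and M. Slowik, \emph{Harnack inequalities on weighted graphs and some applications to the random conductance model}, Probab. Theory Related Fields 164 (2016).
\bibitem{AD} S. Armstrong and P. Dario, \emph{Elliptic regularity and quantitative homogenization on percolation clusters}, Comm. Pure Appl. Math. 71 (2018).
\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).
\bibitem{Bar} M. T. Barlow, \emph{Random walks on supercritical percolation clusters}, Ann. Probab. 32 (2004).
\bibitem{BH} M. T. Barlow and B. M. Hambly, \emph{Parabolic Harnack inequality and local limit theorem for percolation clusters}, Electron. J. Probab. 14 (2009).
\bibitem{BDKY} I. Benjamini, H. Duminil-Copin, G. Kozma and A. Yadin, \emph{Disorder, entropy and harmonic functions}, Ann. Probab. 43 (2015).
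\bibitem{BT} I. Benjamini and R. Tessera, \emph{First passage percolation on nilpotent Cayley graphs and beyond}, arXiv:1410.3292.
\bibitem{BB} N. Berger and M. Biskup, \emph{Quenched invariance principle for simple random walk on percolation clusters}, Probab. Theory Related Fields 137 (2007).
\bibitem{BMT} M. Biroli, U. Mosco and N. Tchou, \emph{Homogenization for degenerate operators with periodical coefficients with respect to the Heisenberg group}, C. R. Acad. Sci. Paris 322 (1996).
\bibitem{Bre} E. Breuillard, \emph{Geometry of locally compact groups of polynomial growth and shape of large balls}, Groups Geom. Dyn. 8 (2014).
\bibitem{Cal} A. P. Calder\'on, \emph{A general ergodic theorem}, Ann. of Math. 58 (1953).
\bibitem{CF} M. Cantrell and A. Furman, \emph{Asymptotic shapes for ergodic families of metrics on nilpotent groups}, Groups Geom. Dyn. 11 (2017).
\bibitem{CMT} D. Contreras, S. Martineau and V. Tassion, \emph{Supercritical percolation on graphs of polynomial growth}, Duke Math. J. 173 (2024).
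\bibitem{CR} P. Cr\'epel and A. Raugi, \emph{Th\'eor\`eme central limite sur les groupes nilpotents}, Ann. Inst. H. Poincar\'e Sect. B 14 (1978).
\bibitem{DNS} J.-D. Deuschel, T. A. Nguyen and M. Slowik, \emph{Quenched invariance principles for the random conductance model on a random graph with degenerate ergodic weights}, Probab. Theory Related Fields 170 (2018).
\bibitem{Fol} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975).
\bibitem{Gui} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973).
\bibitem{Hor} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967).
\bibitem{IKN} S. Ishiwata, H. Kawabi and R. Namba, \emph{Central limit theorems for non-symmetric random walks on nilpotent covering graphs: Part I}, Electron. J. Probab. 25 (2020).
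\bibitem{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.
\bibitem{Lin} F.-H. Lin, \emph{Asymptotically conic elliptic operators and Liouville type theorems}, in: Geometric analysis and the calculus of variations, International Press, 1996.
\bibitem{MP} P. Mathieu and A. Piatnitski, \emph{Quenched invariance principles for random walks on percolation clusters}, Proc. R. Soc. A 463 (2007).
\bibitem{MPTY} T. Meyerovitch, I. Perl, M. Tointon and A. Yadin, \emph{Polynomials and harmonic functions on discrete groups}, Trans. Amer. Math. Soc. 369 (2017).
\bibitem{Pan} P. Pansu, \emph{Croissance des boules et des g\'eod\'esiques ferm\'ees dans les nilvari\'et\'es}, Ergodic Theory Dynam. Systems 3 (1983).
\bibitem{SS} V. Sidoravicius and A.-S. Sznitman, \emph{Quenched invariance principles for walks on clusters of percolation or among random conductances}, Probab. Theory Related Fields 129 (2004).
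\bibitem{Tro} V. I. Trofimov, \emph{Graphs with polynomial growth}, Math. USSR-Sb. 51 (1985).
\bibitem{VSC} N. Th. Varopoulos, L. Saloff-Coste and T. Coulhon, \emph{Analysis and geometry on groups}, Cambridge University Press, 1992.
\end{thebibliography}

\end{document}
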